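\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
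\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Torsion cohomology in large weight]{On torsion cohomology in large weight for compact arithmetic orbifolds of orthogonal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integral cohomology of a cocompact arithmetic group attached to a quadratic form of signature $(p,q)$, as the highest weight of the coefficients moves along a ray. Analytic torsion determines the growth of the alternating product of the orders of the cohomology groups, and M\"uller and Pfaff conjectured that only the middle degree contributes. For lattices defined over a fixed ring $\Z[1/b]$, we prove the predicted bound in the lowest and the highest $\lfloor(p+q+2)/8\rfloor$ degrees along every nondegenerate ray, and in the lowest and the highest $\lfloor(p+q)/4\rfloor$ degrees along every regular ray. For hyperbolic orbifolds the latter range contains about half of all degrees. The remaining degrees are left open. The main tool is a residue formula which moves homology classes to special cycles and divides the weight by an arbitrarily large number.
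\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $Z$ be a closed Riemannian manifold of dimension $m$, and let $M$ be a local system of lattices on $Z$ with $H^\bullet(Z,M\otimes\R)=0$. By the Cheeger--M\"uller theorem for unimodular flat bundles \cite{Mu93}, the Ray--Singer analytic torsion of $M\otimes\R$ equals, up to normalization,
\begin{equation}\label{eq:alt}
\sum_{k=0}^m(-1)^k\log|H^k(Z,M)|.
\end{equation}
This identity is the arithmetic motivation for the asymptotic study of analytic torsion. Bergeron and Venkatesh \cite{BV} applied it to towers of coverings. For a fixed compact locally symmetric manifold and growing highest weight, the asymptotics were found by M\"uller \cite{Mu12}, Bismut--Ma--Zhang \cite{BMZ} and M\"uller--Pfaff \cite{MP13}. Fedosova \cite{Fe} treated hyperbolic orbifolds. Liu \cite{Liu} treated all compact locally symmetric orbifolds, with an exponentially small remainder.

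However precise they are, such asymptotics do not say which term of \eqref{eq:alt} is large. The purpose of this paper is to bound individual terms.

Let $F$ be a totally real field of degree $f\geq2$. Let $(V,Q)$ be a quadratic space over $F$ of dimension $N=p+q\geq3$. We assume that it has signature $(p,q)$, with $p,q\geq1$, at one real place $\sigma_1$, and that it is positive definite at the others. Put
\[
\bG=\mathrm{Res}_{F/\Q}\SO(V),\qquad r=\lfloor N/2\rfloor,\qquad m=pq .
\]
Let $X$ be the symmetric space of $\SO(p,q)$, and let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup, possibly with torsion. Then $Z=\Gamma\backslash X$ is a compact orbifold of dimension $m$. The fundamental rank is $1$ if $m$ is odd and $0$ otherwise. For $q=1$ we obtain the arithmetic hyperbolic orbifolds of simplest type.

A dominant weight of $\bG$ is a family $\lambda=(\lambda^\sigma)$, indexed by the real places, of integer vectors with
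$\lambda^\sigma_1\geq\dots\geq\lambda^\sigma_{r-1}\geq|\lambda^\sigma_r|$, and with $\lambda_r^\sigma\geq0$ if $N$ is odd. We set $\lambda^\sigma_a=0$ for $a>r$, and we write $E_\lambda$ for the irreducible representation of $\bG(\C)$ with highest weight $\lambda$. The weight is \emph{regular} if it lies on no wall of the Weyl chamber. When $m$ is odd, we call it \emph{nondegenerate} if $\lambda_r^\sigma\neq0$ for all $\sigma$. This means that all its Galois conjugates are nondegenerate in the sense of \cite{BMZ,Liu}.

Fix a $\Gamma$-stable $\cO_F$-lattice $L\subset V$, and let $g_{kl}$ be the matrix entries of $\bG$ in a $\Z$-basis of $L$. Fix an integer $b\geq1$. A $\Gamma$-stable lattice $M$ in a rational representation of $\bG$ is called \emph{admissible} if its matrix coefficients lie in $\Z[1/b][g_{kl}]$. For instance, the saturated sublattices of $L^{\otimes k}$ cut out by subrepresentations are admissible. We say that $M$ \emph{has weight} $\lambda$ if the highest weights in $M\otimes\C$ are obtained from $\lambda$ by permuting the places and changing signs of last coordinates.

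Fix dominant weights $\lambda,\lambda_0$. For $d\in\mathbb N$, let $M_d$ be a lattice of weight $d\lambda+\lambda_0$. For $m$ odd and $\lambda$ proportional to $(1,\dots,1)$ at every place, M\"uller and Pfaff \cite[Theorem 1.1]{MP14} showed that \eqref{eq:alt} is asymptotic to a nonzero multiple of $d\rk M_d$. They conjectured \cite[Conjecture 1.2]{MP14} that
\begin{equation}\label{eq:conj}
\log|H^k(\Gamma,M_d)_\tors|=o(d\rk M_d)\qquad(d\to+\infty)
\end{equation}
for every $k\neq(m+1)/2$. This is the counterpart, for growing weight, of the vanishing part of the Bergeron--Venkatesh conjecture. Our main result proves \eqref{eq:conj} in a range of degrees which grows linearly with $N$.

\begin{theorem}\label{thm:A}
Let the lattices $M_d$ be admissible, with $b$ independent of $d$, and let $1\leq k\leq m$. Then \eqref{eq:conj} holds in each of the following cases.
\begin{enumerate}
\item $m$ is odd, $N\geq8$, $\lambda$ is nondegenerate, and
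$\min(k,m+1-k)\leq (N+2)/8$.
\item $N\geq5$, $\lambda$ is regular, and
$\min(k,m+1-k)\leq N/4$.
\end{enumerate}
\end{theorem}

Part (1) includes the ray of M\"uller and Pfaff. For a hyperbolic orbifold of odd dimension $m\geq5$, part (2) says that along a regular ray the exponential growth detected by analytic torsion can only occur in the degrees
\[
\frac{m+1}{4}<k<\frac{3(m+1)}{4}.
\]

The trivial upper bound for the left side of \eqref{eq:conj} is $O(d\rk M_d)$; see \cite{PR} and Lemma \ref{lem:mod}. To our knowledge, for cocompact groups it had been improved only in the degrees $k=1$ and $k=m$, where the torsion is a group of coinvariants. This was done by Marshall and M\"uller \cite{MaM} for hyperbolic $3$-manifolds, where it settles the problem. More is known for growing level. Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved vanishing of torsion growth below the rational rank, and Slutsky \cite{Sl} proved it for the first integral homology of higher rank lattices. Neither result applies to compact hyperbolic manifolds.

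We do not prove the whole conjecture. Remark \ref{rem:limit} explains where the method stops. We also do not treat lattices which are not admissible.

Theorem \ref{thm:A} follows from a more precise statement, in which the range depends on how singular $\lambda$ is.

\begin{theorem}\label{thm:B}
Let $1\leq c\leq N-4$ be such that
\begin{equation}\label{eq:c}
|\lambda^\sigma_a|>|\lambda^\sigma_{a+c}|\qquad\text{for all $\sigma$ and all }a\leq(N-c)/2 .
\end{equation}
Let $M_d$ be admissible of weight $d\lambda+\lambda_0$. If $4j+3\leq N-c$, then
\[
\log|H_j(\Gamma,M_d)_\tors|=o(d\rk M_d).
\]
\end{theorem}

We now describe the proof. Its core is a statement about polynomial coefficients. Put $h=fNr$. Let $S_d$ be the dual of the lattice of polynomials of degree at most $d$ on $L^r$ with integer coefficients. Its rank is of order $d^h$.

\begin{theorem}\label{thm:C}
Assume that $4j+3\leq N$. For every $\epsilon>0$ there is an integer $D\geq1$ such that, for large $d$,
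\[
\log|D^d\cdot H_j(\Gamma,S_d)_\tors|\leq\epsilon\,d^{h+1}.
\]
\end{theorem}

A polynomial of degree $d$ is determined by its jets of order about $d/T$ on a grid of side $T$, and the number of these data is still $O(d^h)$. A point of the grid is fixed by the fundamental group of a totally geodesic cycle, which acts on the jets with weights of size $d/T$. In Section \ref{sec:res} we lift this interpolation to the level of chains, using the points, lines, planes, and higher flats of several grids. The trivial bound on the corresponding cycles then gives $O(d^{h+1}/T)$.

Two further steps lead to Theorem \ref{thm:B}.
\begin{enumerate}
\item We remove the factor $D^d$, and also the denominators which appear when two admissible lattices are compared. These have the same size as the trivial bound. We show that they are nevertheless negligible, using the vanishing of $\ell^2$-Betti numbers.
\item Theorem \ref{thm:C} controls only an average over weights. We reach a single weight by restricting to cycles of codimension $c$ in $V$, where the branching law provides the average.
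\end{enumerate}

Several ingredients are borrowed. Special cycles with polynomial coefficients come from the theta correspondence of Kudla--Millson and Funke--Millson \cite{KM,FM}. Bergeron, Millson and Moeglin \cite{BMM} used them to describe the cohomology with complex coefficients in low degree. Lefschetz theorems based on totally geodesic hypersurfaces were proved in \cite{BHW}. Our chain map is an algebraic version of the weighted integral formulas of Berndtsson and Andersson, in the form given in \cite{An}. The estimates for small primes rest on L\"uck's approximation theorem \cite{Lu} and on a theorem of Harris \cite{BLLS}.

The plan is the following. Section \ref{sec:lat} deals with lattices and small primes. Section \ref{sec:rep} collects multiplicity estimates and a spectral gap. Section \ref{sec:cyc} reduces bounds on $Z$ to bounds on special cycles. Section \ref{sec:res} proves Theorem \ref{thm:C}, and Section \ref{sec:proof} proves Theorems \ref{thm:A} and \ref{thm:B}.

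The groups $H_j(\Gamma,M)$ and $H^k(\Gamma,M)$ have $O(\rk M)$ generators. By transfer, the logarithms of their torsion exceed those for a fixed subgroup of finite index by at most $O(\rk M)$. \emph{We therefore assume from now on that $\Gamma$ is neat and contained in $\bG(\R)^0$.} We write $C_\bullet(\Gamma,M)$ for the chain complex given by a fixed finite free resolution. We may always replace $b$ by a multiple.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Admissible lattices and small primes}\label{sec:lat}

This section compares the admissible lattices in a given representation. It then shows that the integers occurring in the comparison contribute little to homology.

\subsection{Integer valued functions on $\bG$}

Put $\nu=\dim\bG$. We take $b$ even, and divisible enough for two conditions to hold. First, $\Z[1/b][g_{kl}]$ is the ring of the smooth group scheme $\cG=\mathrm{Res}\,\SO(L)$, with geometrically connected fibres. Second, each $V\otimes_\sigma\overline\Q$ has an orthonormal basis which is a basis of $L$ away from $b$.

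Let $\cO_d$ be the space of functions on $\bG$ given by rational polynomials of degree at most $d$ in the $g_{kl}$, with the action by left translation. Then $\cO_d\otimes\C$ contains $E_\mu$ with multiplicity $\dim E_\mu$ when $|\mu|:=\sum|\mu_a^\sigma|\leq d$, and it contains nothing else. A representation \emph{has degree at most $d$} if its matrix coefficients lie in $\cO_d$. Set
\[
\cI_d=\{\phi\in\cO_d\cap\Z[1/b][g_{kl}]\;:\;\phi(\Gamma)\subset\Z\}.
\]
Since $\Gamma$ is Zariski dense, $\cI_d$ is an admissible lattice in $\cO_d$. It contains the matrix coefficients of every admissible lattice of degree at most $d$.

\begin{definition}
A sequence of positive integers $n_d$ is \emph{smooth} if, for some integer $C$, each $n_d$ divides $\big(b^d\,\mathrm{lcm}(1,\dots,Cd)\big)^C$.
\end{definition}

Smooth sequences satisfy $\log n_d=O(d)$, and they are closed under products.

Let $\mathrm c(\xi)=(1+\xi)(1-\xi)^{-1}$ be the Cayley transform on the Lie algebra $\mathfrak g\subset\mathrm{End}(L)$. For $\phi\in\cO_d$, the function $\det(1-\xi)^d\phi(\mathrm c(\xi))$ is a polynomial of degree at most $fNd$. For a prime $\ell$, the closure $\overline\Gamma$ of $\Gamma$ in $\bG(\Q_\ell)$ is open, by strong approximation for the spin group.

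\begin{lemma}\label{lem:cayley}
Fix $\ell\mid b$, and fix $a\geq1$ with $\mathrm c(\ell^a\mathfrak g_{\Z_\ell})\subset\overline\Gamma$. For $\phi\in\cI_d$ and $x\in\overline\Gamma$, the coefficients of
\[
P(\xi)=\det(1-\ell^a\xi)^d\,\phi(x\,\mathrm c(\ell^a\xi))
\]
have $\ell$-adic absolute value $e^{O(d)}$. Modulo $\ell$, the function $\phi|_{\overline\Gamma}$ is invariant under a principal congruence subgroup of level $O(d)$.
\end{lemma}

\begin{proof}
The polynomial $P$ is integer valued on $\Z_\ell^\nu$. Hence it is a $\Z_\ell$-combination of products of binomials $\binom{\xi_i}{k}$ with $k\leq fNd$. This bounds its coefficients. Modulo $\ell$, these binomials have period $\ell^s$ as soon as $\ell^s>fNd$, and the determinant equals $1$.
\end{proof}

Let $\int$ denote integration against the Haar probability measure of a maximal compact subgroup of $\bG(\C)$. It is the invariant projection of $\cO_d$ onto the constants, so it takes rational values.

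\begin{proposition}\label{prop:haar}
There is a smooth sequence $n_d$ such that $n_d\int\phi\in\Z$ for all $\phi\in\cI_{2d}$.
\end{proposition}

\begin{proof}
Use the orthonormal bases to identify the compact group with $\SO(N)^f$, and parametrize it by Euler angles $\theta_1,\dots,\theta_\nu$. Each angle runs over $[0,\pi]$ or $[0,2\pi]$. The measure is $\prod\sin^{k_i}\theta_i\,d\theta_i$, times a rational number and a power of $\pi$.

The function $\phi$ becomes a Laurent polynomial in the $e^{\sqrt{-1}\theta_i}$, of degree $O(d)$, with algebraic coefficients which are integral away from $b$. Consider a place above $\ell\mid b$. By Gauss's lemma, the maximum of the absolute values of the coefficients defines an absolute value on the function field of $\bG$. The Cayley coordinates are fixed elements of this field. So Lemma \ref{lem:cayley}, with $x=1$, bounds the coefficients by $e^{O(d)}$ at this place.

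Now $\int_0^\pi e^{\sqrt{-1}k\theta}d\theta$ equals $\pi$, $0$ or $2\sqrt{-1}/k$. Thus $\int\phi$ is a Laurent polynomial in $\pi$, whose coefficients are algebraic with a smooth common denominator. Since $\int\phi$ is rational and $\pi$ is transcendental, $\int\phi$ is the constant term.
\end{proof}

We keep the notation $n_d$ for this sequence.

\begin{corollary}\label{cor:isog}
Let $M,M'$ be admissible of degree at most $d$.
\begin{enumerate}
\item If $e$ is the projection onto a sum of rational isotypic components, then $n_d\,eM\subset M$.
\item Suppose that $M\otimes\Q$ embeds in $M'\otimes\Q$. Then for every prime $\ell$ there are $\Gamma$-maps $M\otimes\Z_\ell\to M'\otimes\Z_\ell\to M\otimes\Z_\ell$ with composite $n_d^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The dual of $\cO_d$ is a semisimple algebra. Its sublattice $\cA=\Hom(\cI_d,\Z)$ contains the image of $\Gamma$ and preserves all admissible lattices of degree at most $d$. In particular it preserves $\cI_d$, so it is an order.

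Identify $\cI_d$ with the dual lattice $\cA^\vee$ for the regular trace form. By Schur orthogonality this form becomes
\begin{equation}\label{eq:pair}
(\phi,\phi')\longmapsto\int\phi(g)\phi'(g^{-1}).
\end{equation}
Proposition \ref{prop:haar} gives $n_d\cA^\vee\subset\cA$. A maximal order $\cA'\supset\cA$ lies in $\cA^\vee$, so $n_d\cA'\subset\cA$. Since $e\in\cA'$, we obtain (1).

Over a maximal $\Z_\ell$-order, lattices are projective and are determined by their rational spans \cite[\S\S18, 21]{Re}. Hence $\cA'M$ is a direct summand of $\cA'M'$ at $\ell$. This gives (2).
\end{proof}

\subsection{Moderate lattices}

Consider a sequence of admissible lattices of degree $O(d)$ and rank $d^{O(1)}$. Give them Hermitian norms which are invariant under a fixed maximal compact subgroup of $\bG(\C)$. A fixed element of $\bG(\C)$ then acts with norm $e^{O(d)}$.

We call the sequence \emph{moderate} if the nonzero lattice vectors have norm at least $e^{-O(d)}$, and if the lattice vectors of norm $e^{O(d)}$ span over $\Q$. In a moderate lattice $M$, a ball of radius $e^{O(d)}$ contains $e^{O(d\rk M)}$ points.

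The sequence $S_d$ is moderate. Changing the maximal compact subgroup changes the norms by a factor $e^{O(d)}$. Hence moderate sequences remain moderate on restriction to the orthogonal group of a fixed subspace of $V$.

\begin{lemma}\label{lem:mod}
Let $e$ be as in Corollary \ref{cor:isog}.
\begin{enumerate}
\item The sequence $\cI_d$ is moderate. If $M$ is moderate, so are $eM$ and $M\cap eM$, uniformly in $e$.
\item If $M$ is moderate, every torsion class in $H_j(\Gamma,M)$ contains a cycle of norm $e^{O(d)}$.
\item Every admissible $M$ of degree at most $d$ satisfies
$\log|H_j(\Gamma,M)_\tors|=O(d\rk M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the $L^2$-norm. The monomials span $\cO_d$ and have norm $e^{O(d)}$. A nonzero $\phi\in\cI_d$ pairs nontrivially with some monomial under \eqref{eq:pair}, and the pairing lies in $n_d^{-1}\Z$. This gives the lower bound. The second assertion follows from Corollary \ref{cor:isog}(1), because $e$ is an orthogonal projection.

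(2) A torsion cycle is a real boundary. We reduce it modulo the lattice spanned by a maximal independent set of boundaries of norm $e^{O(d)}$.

(3) For $M=e\cI_d$ this follows from (1) and (2). In general, some power $M^{\oplus u}$ is rationally isomorphic to a direct sum of such lattices. Corollary \ref{cor:isog}(2) then bounds $n_d^2H_j(\Gamma,M)_\tors$. The index of this subgroup is $n_d^{O(\rk M)}$.
\end{proof}

\subsection{Homology modulo smooth integers}

\begin{definition}\label{def:spread}
A dominant weight $\mu$ is \emph{$s$-generic} if $|\mu^\sigma_a|-|\mu^\sigma_{a+1}|\geq s$ for all $\sigma$ and all $1\leq a\leq r$. A sequence of representations $M_d$ of degree $O(d)$ is \emph{spread} if every isotypic component of $M_d\otimes\C$ has dimension $O(d^{-fr}\rk M_d)$.
\end{definition}

Genericity is stable under Galois conjugation. Counting weights shows that, in a spread sequence and for $s\geq1$,
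\begin{equation}\label{eq:nongen}
\text{the weights which are not $s$-generic occupy a proportion $O(s/d)$ of the rank.}
\end{equation}
By Weyl's formula, a $\delta d$-generic weight satisfies
\begin{equation}\label{eq:weyl}
\dim E_\mu\geq c_\delta\, d^{(\nu-fr)/2}.
\end{equation}

\begin{proposition}\label{prop:small}
Assume that $2j\neq m$. If $M_d$ is admissible and spread, and if $n'_d$ is smooth, then
\[
\log|H_j(\Gamma,M_d/n'_d)|=o(d\rk M_d).
\]
\end{proposition}

\begin{proof}
Let $\square\in M_k(\Z\Gamma)$ be the combinatorial Laplacian in degree $j$. Since $2j\neq m$, it is injective on $\ell^2(\Gamma)^k$ \cite{Bo}. Let $\Gamma\to\Phi_i$ be homomorphisms to finite groups such that each $\gamma\neq1$ eventually has nontrivial image. By the weak convergence of spectral measures \cite{Lu},
\begin{equation}\label{eq:luck}
\dim\ker\big(\square\,|\,\Q[\Phi_i]^k\big)=o(|\Phi_i|).
\end{equation}

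For a finite $\Gamma$-module $A$, put $\kappa(A)=\log|\ker(\square|A^k)|$. The kernel and the cokernel have the same order. So $\kappa$ does not increase on passing to subquotients, and it is subadditive in extensions. Since $\square$ maps cycles to boundaries, we also have $\log|H_j(\Gamma,A)|\leq\kappa(A)$.

We first claim that, for every smooth sequence $n'_d$,
\begin{equation}\label{eq:kappa}
\kappa(\cI_d/n'_d)=o(d^{\nu+1}).
\end{equation}
Fix $\delta>0$. We separate three kinds of primes.

\emph{Primes $\ell\mid b$.} The kernel of $\square$ on the continuous functions $\overline\Gamma\to(\Q_\ell/\Z_\ell)^k$ is the Pontryagin dual of a finitely generated $\Z_\ell[[H]]$-module $B$. Here $H\subset\overline\Gamma$ is a uniform principal congruence subgroup. Let $H_s\subset H$ be the subgroup of level $\ell^s$. Harris's theorem \cite[\S2]{BLLS} says that the dimension of the $H_s$-coinvariants of a finitely generated module, divided by $[H:H_s]$, tends to the rank of the module. It holds both over $\Q_\ell$ and over $\F_\ell$.

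By \eqref{eq:luck}, $B$ has rank $0$. Choose $a$ such that $B'=\ell^aB$ has no $\ell$-torsion. Each element of $B'$ is killed by an element of $\Z_\ell[[H]]$ not divisible by $\ell$. So $B'/\ell$ has rank $0$ over $\F_\ell[[H]]$.

Let $\mathcal Z$ be the kernel of $\square$ on $(\cI_d\otimes\Q_\ell/\Z_\ell)^k$. It is a subgroup of the dual of $B$. The $\ell$-torsion of $\ell^a\mathcal Z$ lies in the dual of $B'/\ell$. By Lemma \ref{lem:cayley} it is fixed by some $H_s$ of index $O(d^\nu)$. Hence it has dimension $o(d^\nu)$, and
\[
\kappa(\cI_d/\ell^{Cd})\leq O(d^\nu)+Cd\cdot o(d^\nu).
\]

\emph{Primes $\ell\nmid b$ with $\ell\leq\delta d$.} Each contributes a factor $d^{O(1)}$ to $n'_d$. By Chebyshev's estimate, their total contribution to $\kappa$ is $O(\delta d^{\nu+1})$.

\emph{Primes with $\delta d<\ell\leq Cd$.} These occur in $n'_d$ with bounded exponent. Let $\phi\in\cI_d/\ell$ be nonzero, and suppose that it vanishes to order $s$ at all points of $\cG(\F_\ell)$. The Cayley transform gives a nonzero polynomial of degree at most $fNd$ which vanishes to order $s$ on at least half of $\F_\ell^\nu$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, we get $s\ell\leq2fNd$.

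Taking jets at the rational points therefore embeds $\cI_d/\ell$ in a free $\F_\ell[\cG(\F_\ell)]$-module of rank $O_\delta(1)$. The matrix of $\square$ on $\Z[\cG(\F_\ell)]^k$ has columns of bounded norm. By Hadamard's inequality its rank drops by $O(\ell^\nu/\log\ell)$ on reduction modulo $\ell$. With \eqref{eq:luck} we obtain $\kappa(\cI_d/\ell)=o(d^\nu)\log\ell$. Summing over $\ell$ gives $o(d^{\nu+1})$.

Letting $\delta\to0$ proves \eqref{eq:kappa}.

Now let $M'\subset M_d$ be the saturated sublattice belonging to the $\delta d$-generic weights. By \eqref{eq:nongen}, the quotient $M_d/M'$ contributes $O(\delta d\rk M_d)$ to $\kappa(M_d/n'_d)$. Let $d'=O(d)$ bound the degree of $M_d$. By \eqref{eq:weyl} and Definition \ref{def:spread}, $M'^{\oplus u}$ embeds rationally in $\cI_{d'}^{\oplus u'}$, where $u=d^\nu$ and $u'=O_\delta(\rk M_d)$. By Corollary \ref{cor:isog}(2), $(M'/n'_d)^{\oplus u}$ is a subquotient of $(\cI_{d'}/n'_dn_{d'}^2)^{\oplus u'}$. We apply \eqref{eq:kappa} and then let $\delta\to0$.
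\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Multiplicities and a spectral gap}\label{sec:rep}

Here we show that the representations which we shall meet are spread. We also show that generic weights are acyclic outside the middle degree, in a quantitative way. In this section $N=2$ is allowed.

\subsection{Multiplicities}

\begin{lemma}\label{lem:GT}
Assume \eqref{eq:c}. Let $V'\subset V$ be a nondegenerate subspace of codimension at least $c$. Then every sequence of weight $d\lambda+\lambda_0$ is spread for $\mathrm{Res}_{F/\Q}\SO(V')$.
\end{lemma}

\begin{proof}
It suffices to treat one place and one irreducible representation. Condition \eqref{eq:c} persists when $c$ increases, so we may assume that the codimension is $c$. Put $r'=\lfloor(N-c)/2\rfloor$.

The Gelfand--Tsetlin basis of $E_\lambda$ is indexed by the integer points of a polytope $P(\lambda)$. This polytope is defined by interlacing inequalities, which are homogeneous and linear in $\lambda$ and the pattern together. One row $\mu$ of the pattern records the $\SO(N-c)$-type.

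Every decreasing sequence $\mu$ with $|\lambda_{a+c}|<\mu_a<|\lambda_a|$ for $a\leq r'$ is such a row. Indeed, the intermediate rows can be taken to be $\max(|\lambda_{a+k}|,\mu_a)$ for $0<k<c$. By \eqref{eq:c}, the projection $P(\lambda)\to\R^{r'}$ therefore has an image with nonempty interior.

The polytope $P(d\lambda+\lambda_0)$ contains an integral translate of $dP(\lambda)$ and lies within bounded distance of $dP(\lambda)$. So the number of its integer points has order $d^{\dim P(\lambda)}$, and each fibre of the projection contains $O(d^{\dim P(\lambda)-r'})$ of them.
\end{proof}

\begin{lemma}\label{lem:pol}
\begin{enumerate}
\item If a representation $W$ of $\bG$ contains $V^r$, then the spaces of polynomials of degree at most $d$ on $W$ form a spread sequence.
\item If $\mu$ is $\delta d$-generic and $|\mu|\leq d/2$, then the $\mu$-isotypic component of $S_d\otimes\C$ has dimension at least $c_\delta d^{h-fr}$.
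\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\C$. At each place choose isotropic vectors $e_1,\dots,e_r$ which define a Borel subgroup $B$, and dual isotropic vectors $e'_1,\dots,e'_r$.

(1) The stabilizer of $(e'_1,\dots,e'_r)$ lies in the unipotent radical opposite to $B$. So the $B$-orbit of this point of $W$ has dimension $\dim B=(\nu+fr)/2$. A $B$-eigenfunction of given weight is determined by its restriction to an affine subspace transversal to this orbit. Thus the multiplicities are $O(d^{\dim W-\dim B})$. Since $\dim E_\mu=O(d^{(\nu-fr)/2})$, we get (1).

(2) Consider one place. By symmetry we may assume $\mu_r\geq0$. For $x\in V^r$, the $r^2$ functions $Q(e_a,x_{a'})$ and the $r(r+1)/2$ invariants $Q(x_a,x_{a'})$ are algebraically independent. By Cauchy's formula, the highest weight vectors of weight $\mu$ among the polynomials in the first set form the $\mathrm{GL}_r$-module of highest weight $\mu$. Its dimension is at least $c_\delta d^{r(r-1)/2}$. Multiplying by polynomials in the invariants, and combining the places, we find multiplicity at least $c_\delta d^{fr^2}$. Since $fr^2+(\nu-fr)/2=h-fr$, the claim follows from \eqref{eq:weyl}.
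\end{proof}

\subsection{A spectral gap for generic weights}

The following is a uniform version of the vanishing theorems in \cite[II.6]{BW} and \cite[Lemma 4.1]{BV}. We normalize the metric so that weights have their Euclidean norm.

\begin{lemma}\label{lem:gap}
There is $s_0\geq1$ such that, if $\mu$ is $s_0$-generic and $2k\neq m$, the Hodge Laplacian on $k$-forms on $Z$ with values in $E_\mu$ is at least $1/4$.
\end{lemma}

\begin{proof}
We use Kuga's lemma. The compact factors do not contribute, so we write $\mu$ for the weight at $\sigma_1$ or for its dual. Let $K=\SO(p)\times\SO(q)$, with maximal torus $\mathfrak t$. Let $\mathfrak p$ be the tangent space of $X$, and let $\mathcal S$ be its spin module. An eigenvalue has the form $|\mu+\rho|^2-|\rho|^2-\pi(\Omega)$. Here $\Omega$ is the Casimir element, and $\pi$ is an irreducible unitary representation which contains a $K$-type $\zeta$ of $\Lambda^k\mathfrak p\otimes E_\mu$.

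Parthasarathy's inequality says that $\pi(\Omega)+|\rho|^2\leq|\xi+\rho_K|^2$ for every $K$-type $\xi$ of $\zeta\otimes\mathcal S$. The squared norms of weights lie in $\frac14\Z$. So it suffices to find one such $\xi$ with $|\xi+\rho_K|<|\mu+\rho|$.

Since $\Lambda^\bullet\mathfrak p$ is a multiple of $\mathcal S\otimes\mathcal S^*$, some $\xi$ occurs both in $\zeta\otimes\mathcal S$ and in $E_\mu\otimes\mathcal S$. Then $\xi+\rho_K$ is the restriction to $\mathfrak t$ of $\mu'+w\rho$, where $\mu'$ is a weight of $E_\mu$ and $w$ lies in the Weyl group. Its norm is smaller than $|\mu+\rho|$ unless $\mu'=w\mu$ and the restriction preserves the norm. For odd $m$ this would force a coordinate of $\mu$ to vanish, so we are done.

Let $m$ be even, and suppose that equality holds. Then $\xi=w\mu+\rho_n$, where $\rho_n$ is the half sum of the noncompact roots which are positive for $w\rho$. Hence $\zeta=w\mu+2\rho_n-\beta$, where $\beta$ is a sum of distinct roots of this kind. The weight $w\mu+2\rho_n$ occurs only in degree $m/2$, so $\beta\neq0$. For large $s_0$, the $K$-type $\xi'=\zeta-\rho_n$ occurs in $\zeta\otimes\mathcal S$, and $\xi'+\rho_K=w(\mu+\rho)-\beta$ is shorter than $\mu+\rho$.
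\end{proof}

\begin{corollary}\label{cor:prim}
Let $M$ be moderate, with $s_0$-generic weights only, and let $2j\neq m$. Then every $z\in C_j(\Gamma,M\otimes\R)$ with $\partial z=0$ is the boundary of a real chain of norm $e^{O(d)}|z|$.
\end{corollary}

\begin{proof}
The statement does not depend on the resolution. By Poincar\'e duality we may use the cochains of degree $m-j$ of a smooth triangulation of $Z$. Integration over simplices has a right inverse which is a cochain map, built from a smooth partition of unity. For a fixed $C^l$-norm on forms, both maps have norm $e^{O(d)}$.

A closed form $\omega$ is the differential of $\mathrm d^*\Delta^{-1}\omega$. In local unitary frames, the lower order coefficients of $\Delta$ are bounded by powers of $d$. So Lemma \ref{lem:gap} and the elliptic estimates bound the $C^0$-norm of this primitive by $d^{O(1)}\|\omega\|_{C^l}$, for $l$ large.
\end{proof}

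%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to special cycles}\label{sec:cyc}

In this section we choose vectors and linear forms which define cycles of large dimension. We then explain how bounds on these cycles give bounds on $Z$.

\subsection{Definite pairs in general position}\label{ss:gp}

A \emph{definite pair} $\bU=(U_+,U_-)$ consists of two $F$-subspaces of $V$, with $\dim U_+<p$ and $\dim U_-<q$, on which $Q_{\sigma_1}$ is positive and negative definite respectively. Their sum is direct and nondegenerate. We call its dimension the dimension of $\bU$. The orthogonal complement $V_\bU$ is indefinite at $\sigma_1$.

Since $\Gamma$ is neat, the stabilizer $\Gamma_\bU$ of the pair fixes $U_+\oplus U_-$ pointwise. It is an arithmetic group for $V_\bU$ which satisfies our standing assumptions. Its symmetric space has dimension
\begin{equation}\label{eq:dimU}
m_\bU\geq\dim V_\bU-1.
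\end{equation}

Each $x\in X$ defines a positive definite majorant $|\cdot|_x^2$ of $Q_{\sigma_1}$. For $R>0$ put
\[
X_\bU=\big\{x\in X: |v|_x^2<R\,|Q_{\sigma_1}(v)|\ \text{ for all nonzero } v\in U_\pm\otimes_{\sigma_1}\R\big\}.
\]
This set is open and convex, and it grows when $\bU$ shrinks. It is relatively compact modulo $\Gamma_\bU$, because by Witt's theorem the orbit of a basis of $U_+\oplus U_-$ is closed.

For small $\delta>0$, take a $\Gamma$-invariant maximal $\delta$-separated subset of $X$. Let $Y$ be the nerve of the cover by the balls of radius $\delta$ around its points. Then $Y$ is contractible, and $\Gamma$ acts freely and cocompactly on it. Its valence is bounded independently of $\delta$. The vertices of a simplex lie in distinct orbits, so they can be ordered invariantly.

Let $Y_\bU\subset Y$ consist of the simplices whose balls have a common point in $X_\bU$. If it is nonempty, it is contractible by the nerve lemma. Its chain complex is then a finite free resolution for $\Gamma_\bU$.

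Fix $j\geq0$ and $k\geq1$ with
\begin{equation}\label{eq:k}
N-k\geq2j+2 .
\end{equation}
We can then split $\{1,\dots,k\}$ into two sets $I_+$ and $I_-$ with
\[
|I_+|\leq\max(0,p-1-j),\qquad |I_-|\leq\max(0,q-1-j).
\]
Given one subset of $V$ for each $a\leq k$, the \emph{pair spanned by them} is formed by the $F$-span of the subsets with $a\in I_+$ and the $F$-span of those with $a\in I_-$.

\begin{lemma}\label{lem:gp}
One can choose $\delta$, $R$ and $\eta>0$, and attach equivariantly to each vertex $x$ of $Y$ and each $a\leq k$ a vector $v^a_x\in V$ and an ordered basis $\Psi^a_x$ of $\Hom_\Q(V,\Q)$, so that the following holds. View $\Psi_x^a$ as linear forms on the $a$-th factor of $V^k$. For a simplex $\tau$ of dimension at most $j$, put $\Psi_\tau=\bigsqcup_{x\in\tau}\bigsqcup_a\Psi_x^a$.
\begin{enumerate}
\item Let $\tau_1,\dots,\tau_k$ be nonempty faces of $\tau$ whose dimensions add up to $i\leq j$. Then the sets $\{v^a_x:x\in\tau_a\}$ span a definite pair of dimension $k+i$.
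\item Let $\Psi\subset\Psi_\tau$, and let $c_\psi\in[1,1+\eta]$ be rational. Then $\Lambda=\{y\in V^k:\psi(y)=c_\psi\text{ for }\psi\in\Psi\}$ is empty or has codimension $|\Psi|$ over $\Q$. If it has dimension $i\leq j$, its projections to the $k$ factors span a definite pair $\bU_\Lambda$ of dimension $k+i$.
\item For each pair $\bU$ in \textup{(1)} or \textup{(2)}, $Y_\bU$ contains every simplex which meets $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find real data for which the spans over $\R$ have the stated dimensions and signs, when all $c_\psi$ equal $1$.

A base point of $X$ gives a decomposition $V\otimes_\Q\R=V_+\oplus V_-\oplus V_0$, where $V_0$ belongs to the definite places. Choose elements $g_x\in\bG(\R)^0$, equivariantly, which move the base point to the vertices $x$. We treat the indices in $I_+$; for $I_-$ one exchanges $V_+$ and $V_-$.

Let $s_\delta$ be multiplication by $\delta$ on $V_-$ and the identity on $V_+\oplus V_0$. Put $A_x=g_xs_\delta$. In the coordinates given by $A_x$, the form $Q_{\sigma_1}$ becomes
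\[
Q_\delta(u)=|u_+|^2-\delta^2|u_-|^2 .
\]
For adjacent $x,y$, the element $g_x^{-1}g_y$ is within $O(\delta)$ of the maximal compact subgroup, which commutes with $s_\delta$. Hence the matrices $A_x^{-1}A_y$ stay in a compact set of invertible matrices independent of $\delta$.

For one vertex $x$ in each orbit, choose the vectors and linear forms independently, with the standard Gaussian law in the coordinates $A_x$. Consider the data on a simplex $\tau$, in the coordinates of one of its vertices. Their density is bounded by a fixed integrable function.

The spans in (1) and (2) have dimension less than $p$. For almost all data they have the expected dimension and project injectively to $V_+$. They are then positive for $Q_\delta$ once $\delta$ is small. By dominated convergence, the probability that a requirement fails on $\tau$ tends to $0$ with $\delta$, uniformly in $\tau$. The event attached to an orbit of simplices shares random variables with a bounded number of the other events. The Lov\'asz local lemma \cite[Chapter 5]{AS} now gives, for small $\delta$, data which satisfy all requirements. Almost surely we have in addition that, in each factor, any $fN$ forms of $\Psi_\tau$ are independent and any $fN+1$ equations $\psi=1$ are incompatible.

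These are finitely many open conditions. So we may take the data rational, and we may let the $c_\psi$ vary in a small interval $[1,1+\eta]$. For rational data, the $F$-span tensored with $\R$ at $\sigma_1$ is the projection of the real span to $V_+\oplus V_-$. This proves (1) and (2). Modulo $\Gamma$, the real spans form a compact family of definite subspaces. Hence (3) holds for large $R$.
\end{proof}

\subsection{Counting cycles}

The rational homology of the special cycles will be small, but not zero. The following notion lets us avoid regulators.

\begin{definition}
A sequence of complexes of normed lattices, indexed by $d$, \emph{has entropy at most $\beta(d)$ in degree $k$} if for every $A$ there is $A'$ with the following property. For large $d$, the $k$-cycles of norm at most $e^{Ad}$ can be divided into at most $e^{\beta(d)}$ parts, so that two cycles in one part differ by the boundary of a chain of norm at most $e^{A'd}$.
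\end{definition}

This notion is unchanged if the norms are modified by factors $e^{O(d)}$. The next lemma is a variant of Gabber's bound for torsion. We prove it by Ruzsa's covering argument.

\begin{lemma}\label{lem:count}
Let $C_\bullet$ be a complex of based lattices with the sup norm. Assume that $\|\partial\|\leq B$, with $B\geq1$, and put $\beta=\dim H_k(C\otimes\Q)$. Let $\cR\subset\Z^n$ be a subgroup of rank $l$, again with the sup norm. For $s\geq1$, the $k$-cycles of $\cR\otimes C_\bullet$ of norm at most $s$ can be divided into at most
\[
(9B)^{l\rk C_k}(3s)^{l\beta}
\]
parts, so that two cycles in one part differ by the boundary of a chain of norm at most $4s$.
\end{lemma}

\begin{proof}
Let $\cR_s$ be the ball of radius $s$ in $\cR$, and let $Z_s$ be the ball of radius $s$ in the group of cycles. Let $W$ be the set of boundaries of chains of norm at most $s$. Choose a maximal family of $z_i\in Z_s$ such that the sets $z_i+W$ are disjoint. Then the sets $z_i+W-W$ cover $Z_s$, and there are at most $|Z_{2Bs}|/|W|$ of them.

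Let $w$ be the rank of $\partial:C_{k+1}\to C_k$. Using $w$ independent columns we get $|W|\geq|\cR_s|^w$. A cycle is determined by $w+\beta$ of its coordinates, so $|Z_{2Bs}|\leq|\cR_{2Bs}|^{w+\beta}$. Covering balls in an $l$-dimensional normed space gives $|\cR_{2Bs}|\leq(9B)^l|\cR_s|$. Finally $|\cR_s|\leq(3s)^l$.
\end{proof}

\subsection{Factorizations}\label{ss:fact}

Let $M=M_d$ be a moderate sequence. A \emph{factorization with multiplier $n$} consists of the following data, for $0\leq i\leq j$.
\begin{itemize}
\item A $\Gamma$-set $\cF_i$ with finitely many orbits, independent of $d$, and an equivariant family of definite pairs $\bU_\Lambda$, $\Lambda\in\cF_i$. The stabilizer of $\Lambda$ is $\Gamma_\Lambda:=\Gamma_{\bU_\Lambda}$. We write $Y_\Lambda$ and $V_\Lambda$ accordingly.
\item A complex of $\Gamma$-modules $P_i=\bigoplus_{\Lambda\in\cF_i}P_\Lambda$, where the $P_\Lambda$ are normed lattices. The differential maps $P_\Lambda$ into finitely many summands $P_{\Lambda'}$, independent of $d$, with $\bU_{\Lambda'}\subset\bU_\Lambda$.
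\item An equivariant map $\pi:P_0\to M$ with $\pi\partial=0$.
\item An equivariant chain map $\Theta:C_i(Y)\otimes M\to P_i$ with $\pi\Theta(x\otimes s)=ns$ for each vertex $x$. The image of $\tau\otimes M$ lies in finitely many summands $P_\Lambda$, independent of $d$. For each of them, $Y_\Lambda$ contains all simplices which meet $\tau$.
\end{itemize}
We require that each component of these maps, and each fixed element of $\Gamma$, have norm $e^{O(d)}$. Put
\begin{equation}\label{eq:B}
\cB_i=\bigoplus_{\Lambda\in\Gamma\backslash\cF_i}P_\Lambda\otimes_{\Gamma_\Lambda}C_\bullet(Y_\Lambda).
\end{equation}

\begin{proposition}\label{prop:descent}
If $\cB_i$ has entropy at most $\beta_i$ in degree $j-i$ for $0\leq i\leq j$, then for large $d$
\[
\log|n\cdot H_j(\Gamma,M)_\tors|\leq\beta_0+\dots+\beta_j .
\]
\end{proposition}

\begin{proof}
Since $Y_\Lambda\subset Y_{\Lambda'}$ when $\bU_{\Lambda'}\subset\bU_\Lambda$, the $\cB_i$ are the columns of a double complex. The Alexander--Whitney formula
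\[
\Phi([x_0,\dots,x_k]\otimes s)=\sum_{i=0}^k\Theta([x_0,\dots,x_i]\otimes s)\otimes[x_i,\dots,x_k]
\]
defines a chain map from $C_\bullet(Y)\otimes_\Gamma M$ to the total complex, in degrees $k\leq j$. The map $\pi$ induces a chain map in the opposite direction, and $\pi\Phi=n$.

Represent the torsion classes by cycles of norm $e^{O(d)}$, using Lemma \ref{lem:mod}, and apply $\Phi$. It remains to bound the number of homology classes of the resulting total cycles.

Suppose that a set of total $j$-cycles of norm $e^{O(d)}$ is supported in the columns $0,\dots,i$. Their components in column $i$ are cycles of $\cB_i$. Divide the set into at most $e^{\beta_i}$ parts accordingly. In each part, subtract one fixed member. Then subtract the total boundaries of the primitives provided by the entropy bound. We obtain total cycles of norm $e^{O(d)}$ supported in the columns $0,\dots,i-1$. After $j+1$ steps all cycles are zero. So there were at most $e^{\beta_0+\dots+\beta_j}$ classes.
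\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A residue formula which lowers the weight}\label{sec:res}

This section is devoted to Theorem \ref{thm:C}. We construct a factorization of $S_d$ in which the groups $\Gamma_\Lambda$ act with degree $O(d/T)$.

The hypothesis $4j+3\leq N$ is condition \eqref{eq:k} for $k=r$. We fix the data of Lemma \ref{lem:gp} for this $k$, and we regard $\A=V^r$ as a $\Q$-vector space of dimension $h$. Let $T\geq1$ be an integer, and put
\[
t=\lceil(d+2)/T\rceil .
\]
Throughout this section, \emph{the letter $C$ denotes constants independent of both $T$ and $d$.}

\subsection{Grids and principal parts}

Let $I$ be the set of the $T$ integers which follow $\lceil1/\eta\rceil T$. For a simplex $\tau$ of dimension at most $j$, let $\cH_\tau$ be the arrangement of the hyperplanes
\[
\{\psi=a\},\qquad\psi\in\Psi_\tau,\quad a\in I .
\]
After a dilation, Lemma \ref{lem:gp}(2) applies to it. So $\cH_\tau$ has normal crossings, and each of its flats $\Lambda$ of dimension $i\leq j$ has a definite pair $\bU_\Lambda$ of dimension $r+i$. Let $\cF_i$ be the set of the $i$-dimensional flats of all the $\cH_\tau$. The stabilizer of such a flat is $\Gamma_\Lambda$, and it fixes the flat pointwise.

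For a flat $\Lambda$ of dimension $i$, let $\cK_\Lambda$ be the local cohomology in degree $h-i$ of the sheaf of $h$-forms on $\A$, at the generic point of $\Lambda$. These groups are summands of the Cousin complex \cite[Chapter IV]{Ha}, which is functorial for affine automorphisms. We denote its differential by $\bar\partial$.

Concretely, take affine coordinates $(u,w)$ with $\Lambda=\{w=0\}$. An element of $\cK_\Lambda$ is uniquely a finite sum
\begin{equation}\label{eq:symb}
\sum_{\alpha\in\mathbb N^{h-i}}\phi_\alpha(u)\,du\,\Big[\frac{dw}{w^{\alpha+1}}\Big],
\end{equation}
where the $\phi_\alpha$ are rational functions. Functions act through their Taylor expansions in $w$, and a symbol is zero if one of its exponents is not positive. If the $\phi_\alpha$ have poles only along hyperplanes, then $\bar\partial$ is the sum of the principal parts along these hyperplanes. One may equally think of \eqref{eq:symb} as a residue current.

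Choose $\varepsilon\in F$ which is negative at $\sigma_1$ and positive at the other places. Equip $\A$ with the invariant form which is $\mathrm{Tr}_{F/\Q}Q$ on the factors in $I_+$ and $\mathrm{Tr}_{F/\Q}\,\varepsilon Q$ on those in $I_-$. For $\Lambda\in\cF_i$, this form is positive definite on the direction of $\Lambda$. Let $W_\Lambda$ be the orthogonal complement of that direction. It contains $V_\Lambda^r$.

We always take $u$ constant along $W_\Lambda$, and $w$ dual to a basis of $W_\Lambda\cap L^r$. The symbols with $|\alpha|\leq l$ then span a $\Gamma_\Lambda$-lattice $S_l(W_\Lambda)$. It is dual to the integral polynomials of degree at most $l$ on $W_\Lambda$. The group $\Gamma_\Lambda$ acts on \eqref{eq:symb} through the symbols only.

At points, the residue pairing with polynomials gives an equivariant map
\[
\pi:\bigoplus_{\Lambda\in\cF_0}\cK_\Lambda\longrightarrow S_d\otimes\Q .
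\]

\subsection{The chain map}

Put $\varpi(u)=\prod_{a\in I}(u-a)^t$. Its degree is $Tt\geq d+2$. Let $y$ be the variable on $\A$, and let $z\in\A$ be a parameter. For a linear form $\psi$ set
\begin{equation}\label{eq:hq}
\mathsf h_\psi=\frac{\varpi(\psi(z))}{\varpi(\psi(y))},\qquad
\mathsf q_\psi=\frac{\mathsf h_\psi-1}{\psi(y)-\psi(z)}\,d\psi(y).
\end{equation}
Both are polynomials in $z$. Their coefficients are rational functions of $\psi(y)$, with poles of order at most $t$ at the points of $I$. These functions have degree $-Tt$ in the case of $\mathsf h_\psi$, and negative degree in the case of $\mathsf q_\psi$.

Let $\mathsf O=\Q[y,z]$. We compute in the tensor product over $\mathsf O$ of the differential forms in $y$ with the two-term complexes
\[
\mathsf O[\varpi(\psi(y))^{-1}]\xrightarrow{\ \bar\partial\ }\mathsf O[\varpi(\psi(y))^{-1}]/\mathsf O,\qquad\psi\in\Psi_\tau ,
\]
with the usual sign rule. Elements which involve disjoint sets of forms $\psi$ can be multiplied, and we only use such products. Because $\cH_\tau$ has normal crossings, the part of form degree $h$ is a subcomplex of the Cousin complex. In it, a product with $h-i$ factors of $\bar\partial$-degree one is a sum of elements of the groups $\cK_\Lambda$, over the $i$-dimensional flats cut out by these factors.

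Let $\nabla$ be contraction with the vector field $y-z$, minus $\bar\partial$. It is an odd derivation, and $\nabla^2=0$. The element
\[
\mathsf g_\psi=1+\nabla\mathsf q_\psi=\mathsf h_\psi-\bar\partial\mathsf q_\psi
\]
is even and $\nabla$-closed. For a vertex $x$ with $\Psi_x=(\psi_1,\dots,\psi_h)$, put
\[
\mathsf G_x=\mathsf g_{\psi_1}\cdots\mathsf g_{\psi_h},\qquad
\mathsf Q_x=\sum_{k=1}^h\mathsf g_{\psi_1}\cdots\mathsf g_{\psi_{k-1}}\mathsf q_{\psi_k}.
\]
Then $\nabla\mathsf Q_x=\mathsf G_x-1$. For $\tau=[x_0,\dots,x_i]$ we define
\begin{equation}\label{eq:theta}
\theta(\tau)=\sum_{k=0}^i(-1)^k\,\mathsf G_{x_k}\,\mathsf Q_{x_0}\cdots\widehat{\mathsf Q_{x_k}}\cdots\mathsf Q_{x_i}.
\end{equation}
In each term of $\theta(\tau)$, the form degree exceeds the $\bar\partial$-degree by $i$. So its component of form degree $h$ is a polynomial in $z$ with values in $\bigoplus_{\Lambda\in\cF_i}\cK_\Lambda$.

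Extend $s\in S_d$ to all polynomials in $z$, by zero on the homogeneous polynomials of degree larger than $d$. Let $\Theta(\tau\otimes s)$ be the value of $s$ on the component just described. The map $\Theta$ is $\Gamma$-equivariant.

\begin{proposition}\label{prop:chain}
The map $\Theta$ is a chain map for the differential $\partial=-\bar\partial$. For a suitable universal sign in the definition of $\pi$, we have $\pi\Theta(x\otimes s)=s$.
\end{proposition}

\begin{proof}
Put $\Pi(\tau)=\mathsf Q_{x_0}\cdots\mathsf Q_{x_i}$ and $\Pi(\emptyset)=1$. In the augmented chain complex we have
\[
\nabla\Pi(\tau)=\theta(\tau)-\Pi(\partial\tau).
\]
Applying $\nabla$ gives $\nabla\theta(\tau)=\nabla\Pi(\partial\tau)=\theta(\partial\tau)$ for $i\geq1$. The contraction does not contribute in form degree $h$. This proves the first assertion.

The top component of $\theta(x)=\mathsf G_x$ is $\prod_k(-\bar\partial\mathsf q_{\psi_k})$. For a polynomial $\phi$ in one variable, of degree less than $Tt$, Hermite's interpolation formula reads
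\[
\sum_{a\in I}\operatorname*{Res}_{u=a}\ \phi(u)\,\frac{\varpi(u)-\varpi(v)}{(u-v)\,\varpi(u)}\,du=\phi(v).
\]
We apply it in each of the coordinates $\psi_1,\dots,\psi_h$. It shows that the residue pairing of $\mathsf G_x$ with a polynomial $\phi$ of degree at most $d$ is $\phi(z)$.
\end{proof}

\subsection{A subcomplex of small weight}

The map $\pi$ does not vanish on all boundaries, because of residues at infinity. We therefore impose a decay condition. Put $l_i=2^{j-i}(h+1)$.

For an $i$-dimensional flat $\Lambda$ of $\cH_\tau$, let $\cR_{\Lambda,\tau}$ be the space of the forms $\phi(u)\,du$ on $\Lambda$ with the following two properties.
\begin{itemize}
\item The poles of $\phi$ lie on the hyperplanes cut out on $\Lambda$ by $\cH_\tau$, and they have order at most $l_it$.
\item For every nonzero vector $\vec v$ parallel to $\Lambda$, the degree $\deg_{\vec v}\phi$ of $\phi$ on a general line of direction $\vec v$ is at most $-Tt$.
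\end{itemize}
Let $\cR_\Lambda^\Q$ be the sum of the $\cR_{\Lambda,\tau}$, over all $\tau$ for which $\Lambda$ is a flat of $\cH_\tau$. Set
\[
P_\Lambda^\Q=\cR^\Q_\Lambda\otimes S_{l_it}(W_\Lambda)\subset\cK_\Lambda .
\]

\begin{lemma}\label{lem:sub}
The spaces $P^\Q_i=\bigoplus_{\Lambda\in\cF_i}P^\Q_\Lambda$, $0\leq i\leq j$, form a $\Gamma$-stable subcomplex. It contains the image of $\Theta$, and $\pi\partial=0$ on it.
\end{lemma}

\begin{proof}
Consider a rational function whose denominator is a product of affine forms. Differentiation does not increase $\deg_{\vec v}$. Neither does restriction to a flat parallel to $\vec v$ on which the denominator is not identically zero, because each affine factor keeps its degree.

Let $\Lambda'=\{u_1=0\}$ be a polar hyperplane in $\Lambda$, with the other coordinates $u_k$ constant along $W_{\Lambda'}\supset W_\Lambda$. The coefficients of the principal part along $\Lambda'$ are restrictions of derivatives of $u_1^{l_it}\phi$, of order less than $l_it$. So they keep the decay. The orders of the poles and of the symbols are at most doubled. Thus we have a subcomplex.

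Expand \eqref{eq:theta}. Each resulting term is a product of factors $\mathsf h_\psi$, $\mathsf q_\psi$ and $\bar\partial\mathsf q_\psi$. For some vertex $x$, every $\psi\in\Psi_x$ occurs in it as $\mathsf h_\psi$ or as $\bar\partial\mathsf q_\psi$. The coefficients of this term on a flat $\Lambda$ are combinations of derivatives, of order at most $ht$, of the product of the factors without $\bar\partial$. This bounds the orders of the poles and of the symbols.

Let $\vec v\neq0$ be parallel to $\Lambda$. Since $\Psi_x$ is a basis, some $\psi\in\Psi_x$ has $\psi(\vec v)\neq0$. This form is not constant on $\Lambda$, so it occurs as $\mathsf h_\psi$, of degree $-Tt$. All other factors have degree at most $0$. Hence the image of $\Theta$ lies in the subcomplex.

Finally, on a line, $\pi\partial$ evaluated on a polynomial of degree at most $d$ is the sum of all finite residues of a rational function of degree at most $d-Tt\leq-2$. This sum is zero.
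\end{proof}

\begin{lemma}\label{lem:flats}
Fix a simplex $\tau$ of $Y$. The flats $\Lambda\in\cF_i$ with $\tau\in Y_\Lambda$ have their directions in a finite set independent of $T$, and there are at most $CT^{h-i}$ of them. Each $\Lambda\in\cF_i$ contains at most $CT$ members of $\cF_{i-1}$.
\end{lemma}

\begin{proof}
Up to $\Gamma$, a flat $\Lambda$ is the solution set of one of finitely many linear systems, with an integral right side of size at most $CT$. So its direction is spanned by vectors $\vec v\in L^r$, and it contains a point $y$ with bounded denominator, such that at every place the values of $Q$ on the coordinates of $\vec v$ and of $y$ are bounded by $C$ and by $CT^2$ respectively. These conditions are $\Gamma$-invariant.

If $\tau\in Y_\Lambda$, then $X_{\bU_\Lambda}$ contains a point near $\tau$. By the definition of $X_{\bU_\Lambda}$, we get $|\vec v|\leq C$ and $|y|\leq CT$ in a fixed Euclidean norm. So there are finitely many directions. For each of them, $\Lambda$ is determined by a point of norm at most $CT$ in a fixed lattice of rank $h-i$.

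For the last assertion we may translate $\Lambda$ so that $Y_\Lambda$ contains one of finitely many simplices $\tau$. If $\Lambda'\subset\Lambda$, then $\tau\in Y_{\Lambda'}$. So $\Lambda'$ has one of boundedly many directions, and each direction gives at most $CT$ hyperplanes of $\Lambda$.
\end{proof}

Let $\Delta_\Lambda$ be the product of integral equations of the members of $\cF_{i-1}$ contained in $\Lambda$. Each element of $\cR_\Lambda^\Q$ can be written as
\[
P(u)\,\Delta_\Lambda(u)^{-l_it}\,du,\qquad\deg P\leq CTt .
\]
Let $\cR_\Lambda$ be the lattice of the elements with $P\in\Z[u]$, normed by the largest coefficient of $P$. We make these choices on orbit representatives and transport them by $\Gamma$. Then
\begin{equation}\label{eq:rkR}
\rk\cR_\Lambda\leq C(Tt)^i .
\end{equation}

\begin{lemma}\label{lem:height}
For fixed $T$ there is an integer $D_0$ with the following property. With respect to the lattices $\cR_\Lambda\otimes S_{l_it}(W_\Lambda)$ and $S_d$, the maps $D_0^d\Theta$, $D_0^d\partial$ and $D_0^d\pi$ are integral, and their components have norm $e^{O(d)}$.
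\end{lemma}

\begin{proof}
Up to $\Gamma$ there are finitely many components. Each of them acts on rational functions whose numerators have degree $O(d)$, and whose denominators are products of $O(d)$ affine forms from a fixed finite list. It is a composite of a bounded number of operations of four kinds:
\begin{itemize}
\item multiplication by a coefficient of \eqref{eq:hq};
\item a fixed affine substitution;
\item extraction of a Taylor or Laurent coefficient of order $O(d)$;
\item multiplication or exact division of a numerator by $O(d)$ forms from the list.
\end{itemize}
Each operation multiplies sizes by $e^{O(d)}$ and introduces a denominator dividing the $d$-th power of a fixed integer. For the third kind this follows from the binomial theorem. For exact division it follows from Gauss's lemma and from Gelfond's inequality for the height of a factor.
\end{proof}

Put $P_\Lambda=D_0^{id}\,\cR_\Lambda\otimes S_{l_it}(W_\Lambda)$. Replace $\Theta$ by $D_0^{(j+1)d}\Theta$ and $\pi$ by $D_0^d\pi$. By Lemma \ref{lem:gp}(3), Proposition \ref{prop:chain} and Lemmas \ref{lem:sub} and \ref{lem:height}, we obtain a factorization of $S_d$. Its multiplier is $D^d$, where $D=D_0^{j+2}$.

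\subsection{A proof of Theorem \ref{thm:C}}

The column $\cB_i$ in \eqref{eq:B} is the direct sum, over $\Lambda\in\Gamma\backslash\cF_i$, of the complexes $\cR_\Lambda\otimes C^\Lambda_\bullet$, where
\[
C^\Lambda_\bullet=S_{l_it}(W_\Lambda)\otimes_{\Gamma_\Lambda}C_\bullet(Y_\Lambda).
\]
We estimate the three quantities which enter Lemma \ref{lem:count}.

\emph{Norms.} For each simplex $\tau\in Y_\Lambda$, choose a basis of $W_\Lambda\cap L^r$. We choose it equivariantly, and depending only on $\tau$ and on the direction of $\Lambda$. By Lemma \ref{lem:flats}, only finitely many transition matrices occur between a simplex and its faces, and they do not depend on $T$. In the resulting bases, the differential of $C_\bullet^\Lambda$ has norm at most $e^{Ct}$.

\emph{Ranks.} We count the pairs $(\tau,\Lambda)$ modulo $\Gamma$ by fixing $\tau$ first. Lemma \ref{lem:flats} and \eqref{eq:rkR} give, for $d\geq T$,
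\[
\sum_{\Lambda\in\Gamma\backslash\cF_i}\rk\cR_\Lambda\cdot\rk C^\Lambda_{j-i}\leq C\,T^{h-i}\,(Tt)^i\,t^{h-i}\leq Cd^h .
\]

\emph{Betti numbers.} We have $\dim V_\Lambda=N-r-i\geq2j+2-i$. By \eqref{eq:dimU}, the symmetric space of $\Gamma_\Lambda$ has dimension larger than $2(j-i)$. So by Lemma \ref{lem:gap}, the $s_0$-generic weights have no rational homology in degree $j-i$. Since $W_\Lambda\supset V_\Lambda^r$, Lemma \ref{lem:pol}(1) shows that $S_{l_it}(W_\Lambda)$ is spread. By \eqref{eq:nongen},
\[
\sum_{\Lambda\in\Gamma\backslash\cF_i}\rk\cR_\Lambda\cdot\dim H_{j-i}(C^\Lambda\otimes\Q)=O_T(d^{h-1}).
\]

Now apply Lemma \ref{lem:count} with $s=e^{Ad}$. The logarithm of the number of parts is at most $Ctd^h+O_{T,A}(d^h)$. Hence $\cB_i$ has entropy at most $Cd^{h+1}/T$ in degree $j-i$. Proposition \ref{prop:descent} gives, for large $d$,
\[
\log|D^d\cdot H_j(\Gamma,S_d)_\tors|\leq Cd^{h+1}/T .
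\]
Since $C$ does not depend on $T$, Theorem \ref{thm:C} follows. \qed

\begin{remark}\label{rem:limit}
The restriction on $j$ is used in the estimate of the Betti numbers. Take $q=1$ and the first $j$ with $4j+3>N$. Then, for some $i$, the cycles attached to $\cF_i$ have dimension exactly $2(j-i)$. Their middle homology has positive density, and Lemma \ref{lem:count} gives nothing better than the trivial bound. A new idea seems to be needed in the remaining degrees.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A proof of Theorem \ref{thm:B}}\label{sec:proof}

We first extend Theorem \ref{thm:C} to all spread sequences. We then apply the result on special cycles.

\subsection{Spread coefficients}

\begin{proposition}\label{prop:spread}
If $4j+3\leq N$, and if $M_d$ is admissible and spread, then
\[
\log|H_j(\Gamma,M_d)_\tors|=o(d\rk M_d).
\]
\end{proposition}

\begin{proof}
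Write $H=H_j(\Gamma,M_d)_\tors$, and fix $\delta>0$. Let $M''$ be the projection of $M_d$ to the sum of the components whose weights are not $\delta d$-generic. By \eqref{eq:nongen} and Lemma \ref{lem:mod}(3),
\[
\log|H_j(\Gamma,M'')_\tors|=O(\delta d\rk M_d).
\]

Let $d'$ be a fixed multiple of $d$ which is at least twice the degree of $M_d$. By Lemma \ref{lem:pol}(2), $M_d^{\oplus u}$ embeds rationally in $S_{d'}^{\oplus u'}\oplus M''^{\oplus u}$, where $u=d^h$ and $u'=O_\delta(\rk M_d)$. Given $\epsilon>0$, let $D$ be as in Theorem \ref{thm:C}, and put $n'=D^{d'}n_{d'}^2$. Corollary \ref{cor:isog}(2) gives
\[
\log|n'H|\leq\big(O_\delta(\epsilon)+O(\delta)\big)\,d\rk M_d .
\]

The group $H/n'H$ embeds in $H_j(\Gamma,M_d/n')$. We have $2j<N-1\leq m$. So Proposition \ref{prop:small}, applied with $bD$ in place of $b$, gives $\log|H/n'H|=o(d\rk M_d)$. We let $d\to\infty$, then $\epsilon\to0$, and then $\delta\to0$.
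\end{proof}

\begin{corollary}\label{cor:entropy}
Assume in addition that $N\geq4$ and that $M_d$ is moderate. Then, for every $\epsilon>0$, the complex $C_\bullet(\Gamma,M_d)$ has entropy at most $\epsilon d\rk M_d$ in degree $j$.
\end{corollary}

\begin{proof}
Let $e$ be the projection onto the $s_0$-generic components, and put $M'=M_d\cap eM_d$. By Lemma \ref{lem:mod}(1), both $M'$ and $(1-e)M_d$ are moderate. The latter has rank $O(\rk M_d/d)$.

We first sort the cycles $z$ of norm at most $e^{Ad}$ by the value of $(1-e)z$. This gives $e^{O_A(\rk M_d)}$ parts. Within one part, the differences are cycles with values in $M'$. We sort them further by their classes in $H_j(\Gamma,M')$. This group is finite by Lemma \ref{lem:gap}, and its order is $e^{o(d\rk M_d)}$ by Proposition \ref{prop:spread}.

It remains to show that a boundary $z=\partial y$ in $C_j(\Gamma,M')$ of norm $e^{O(d)}$ has an integral primitive of norm $e^{O(d)}$. Corollary \ref{cor:prim} provides such a primitive $y'$ with real coefficients. Our hypotheses give $2(j+1)<N-1\leq m$. So the real cycle $y-y'$ is a real boundary. Since $M'$ is moderate, $y-y'$ lies within distance $e^{O(d)}$ of an integral boundary. We subtract this boundary from $y$.
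\end{proof}

\subsection{A single weight}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Lemma \ref{lem:gp} with $k=c$. Let $\mathcal T_\bullet$ be the chain complex whose $i$-chains are freely generated by the tuples in $V^{i+1}$. The maps $x\mapsto v_x^a$ and the iterated Alexander--Whitney map give an equivariant chain map
\[
C_\bullet(Y)\longrightarrow\mathcal T_\bullet^{\otimes c}
\]
which preserves the augmentations.

In degree $i\leq j$, its image lies in the span of the set $\cF_i$ of the tensors $\bigotimes_a(v^a_x)_{x\in\tau_a}$ described in Lemma \ref{lem:gp}(1). These spans form a subcomplex. Tensoring with a moderate sequence $M$, we obtain a factorization with multiplier $1$, in which $P_\Lambda=M$.

For $\Lambda\in\cF_i$ we have $\dim V_\Lambda=N-c-i$. The hypotheses imply
\begin{equation}\label{eq:dimV}
\dim V_\Lambda\geq\max\big(4,\ 4(j-i)+3\big).
\end{equation}
By Lemma \ref{lem:GT}, every sequence of weight $d\lambda+\lambda_0$ is spread for $V_\Lambda$. Admissible lattices remain admissible for $V_\Lambda$, after $b$ is enlarged.

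Let $d'=O(d)$ bound the degree of $M_d$. Let $J=e\cI_{d'}$, where $e$ projects onto one rational isotypic component of weight $d\lambda+\lambda_0$. Then $J$ is moderate. By \eqref{eq:dimV}, Corollary \ref{cor:entropy} applies to $\Gamma_\Lambda$ and $J$ in degree $j-i$. There are finitely many orbits of $\Lambda$. So Proposition \ref{prop:descent} gives
\[
\log|H_j(\Gamma,J)_\tors|=o(d\rk J).
\]
Some power of $M_d$ is rationally isomorphic to a direct sum of such lattices $J$. With $n'=n_{d'}^2$, Corollary \ref{cor:isog}(2) yields
\begin{equation}\label{eq:final1}
\log|n'H_j(\Gamma,M_d)_\tors|=o(d\rk M_d).
\end{equation}

Now take the coefficients $M_d/n'$. The maps $\Phi$ and $\pi$ in the proof of Proposition \ref{prop:descent} show that $H_j(\Gamma,M_d/n')$ is a quotient of the homology of the total complex. Filtering by columns, and applying Proposition \ref{prop:small} to each $\Gamma_\Lambda$, we get
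\begin{equation}\label{eq:final2}
\log|H_j(\Gamma,M_d/n')|\leq\sum_{i=0}^j\ \sum_{\Lambda\in\Gamma\backslash\cF_i}\log|H_{j-i}(\Gamma_\Lambda,M_d/n')|=o(d\rk M_d).
\end{equation}
The quotient $H_j(\Gamma,M_d)_\tors/n'$ embeds in $H_j(\Gamma,M_d/n')$. So \eqref{eq:final1} and \eqref{eq:final2} prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A nondegenerate weight satisfies \eqref{eq:c} with $c=N/2$, and a regular weight satisfies it with $c=1$. In both cases $c\leq N-4$. The dual lattice $M_d^*$ is admissible of weight $d\lambda+\lambda_0$. The universal coefficient theorem and Poincar\'e duality on the oriented manifold $Z$ give
\[
|H^k(\Gamma,M_d)_\tors|=|H_{k-1}(\Gamma,M_d^*)_\tors|=|H_{m-k}(\Gamma,M_d)_\tors| .
\]
So Theorem \ref{thm:B} yields \eqref{eq:conj} whenever $\min(k,m+1-k)\leq(N-c+1)/4$. This bound equals $(N+2)/8$ in case (1) and $N/4$ in case (2).
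\end{proof}

\end{document}
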